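\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\hh}{\widehat h}
\newcommand{\ha}{h_{\mathrm{aff}}}
\newcommand{\M}{\mathcal M}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\divi}{div}

\begin{document}

\title{The height of the partial quotients of a hyperelliptic continued fraction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small\textsc{R\'esum\'e} : Soit $D$ un polyn\^ome sans facteur carr\'e \`a coefficients alg\'ebriques. On d\'etermine le comportement asymptotique de la hauteur des quotients partiels de $\sqrt D$, en tout genre.}

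\medskip

\noindent{\small\textsc{Abstract} : Let $D$ be a squarefree polynomial with algebraic coefficients such that the continued fraction $[a_0,a_1,\dots]$ of $\sqrt D$ is not periodic. We determine the asymptotic behaviour of the height of $a_n$, in every genus. On each residue class modulo a suitable integer, either $a_n$ is eventually constant up to a scalar, or its height is asymptotic to a positive multiple of $n^2$. If the Jacobian of $u^2=D(t)$ is simple, the constant is a N\'eron--Tate height, and the affine height of $a_n$ grows faster than $n^2$ for almost all $n$. The proof bounds a sum of local heights relative to a subvariety of codimension~$2$.}

\section{Heights in hyperelliptic continued fractions}

\subsection{Presentation}

Let $D\in\Qb[t]$ be monic and squarefree of degree $2g+2$, with $g\geq1$. The series $\sqrt D=t^{g+1}+\cdots$ of $\Qb((1/t))$ has a continued fraction expansion $[a_0,a_1,\dots]$ whose partial quotients $a_n$ are polynomials. Let $C$ be the smooth projective curve $u^2=D(t)$ and $J$ its Jacobian. Let $\infty_\pm$ be the points at infinity where $u/t^{g+1}=\pm1$, and put
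$$\delta=[\infty_--\infty_+]\in J(\Qb).$$
It has been known since Abel that three conditions are equivalent: the expansion is periodic; the equation $p^2-Dq^2=1$ has a polynomial solution with $q\neq0$; the point $\delta$ has finite order (see \cite{PT,Zan}). The polynomial $D$ is then called \emph{Pellian}. In the opposite case, which is the usual one, the coefficients of the $a_n$ are observed to become very complicated.

For a nonzero $a\in\Qb[t]$, let $h(a)$ be the absolute logarithmic Weil height of its vector of coefficients, viewed as a projective point. Let $\ha(a)\geq h(a)$ be the height of this vector with an extra coordinate $1$.

\begin{question}\label{question}
Assume that $D$ is not Pellian. How does $h(a_n)$ grow? In particular, does every partial quotient have height $\gg n^2$, apart from those which recur periodically up to a scalar?
\end{question}

For $g=1$, the $a_n$ are expressed through the multiples of a point on an elliptic curve (W.~Adams and M.~Razar \cite{AR}), and the answer follows from the functoriality of heights. In arbitrary genus, E.~Bombieri and P.~Cohen \cite{BC} proved that the heights of the convergents grow quadratically. For the partial quotients, the strongest statement that we know is in \cite{Zan}.

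\begin{thm}[Zannier]\label{zannier}
Assume that $D$ is not Pellian. Then the sequence $(\deg a_n)$ is eventually periodic and $h(a_n)=O(n^2)$. Moreover there is an integer $M$ such that, for all large $n$,
$$\max_{0\leq j\leq M}\ha(a_{n-j})\gg n^2.$$
\end{thm}

This lower bound concerns a block of consecutive terms and their affine heights. There is a geometric obstacle to treating a single term. Up to a scalar, $a_n$ is the value of a rational map at a multiple of $\delta$. For $g\geq2$ this map is typically a pencil with a base locus of codimension $2$, and its numerator and denominator might cancel almost entirely. Excluding this is a problem about greatest common divisors.

For tori, such problems go back to Y.~Bugeaud, P.~Corvaja and U.~Zannier \cite{BCZ}. For abelian varieties, J.~Silverman \cite{Sil} derived the expected bounds from Vojta's conjecture for blow-ups. The case of abelian surfaces is the subject of the recent preprint \cite{Surf}, and G.~Gao \cite{Gao} has treated abelian varieties over complex function fields.

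\subsection{Results}

The first theorem answers Question \ref{question}.

\begin{thm}\label{general}
Assume that $D$ is not Pellian. There are an integer $\rho\geq1$ and real numbers $c_0,\dots,c_{\rho-1}\geq0$ such that
$$h(a_n)=(c_j+o(1))\,n^2\qquad\text{as } n\to\infty,\quad n\equiv j \pmod\rho .$$
Moreover $c_j=0$ if and only if the $a_n$, for all large $n\equiv j \pmod\rho$, are proportional to one another.
\end{thm}

\begin{ex}
The exceptional classes cannot be left out. Let $D$ be an even sextic which is not Pellian. Then $\sqrt D$ is odd, so all the $a_n$ are odd. For $n\geq1$ they have degree at most $2$, so they are all multiples of $t$.
\end{ex}

In the main case there is a single constant, which can be identified. Let $\Theta\subset J$ be the set of classes $x$ such that $x+(g-1)\infty_-$ is effective. Let $\hh_J$ be the N\'eron--Tate height attached to $\Theta+[-1]^*\Theta$.

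\begin{thm}\label{dense}
Assume that $\Z\delta$ is Zariski dense in $J$, as happens when $J$ is simple and $D$ is not Pellian. Then
$$\lim_{n\to\infty}\frac{h(a_n)}{n^2}=\hh_J(\delta)>0.$$
\end{thm}

The affine height behaves differently: $n^2$ is not its true order of growth.

\begin{thm}\label{affine}
Assume that $\Z\delta$ is Zariski dense in $J$. For every $B>0$, the set of integers $n$ such that $\ha(a_n)\leq Bn^2$ has density zero.
\end{thm}

We shall deduce two corollaries.

\begin{cor}\label{gap}
Suppose that $h(a_n)=o(n^2)$ as $n$ runs through some infinite set. Then these $a_n$ fall into finitely many proportionality classes, and either $D$ is Pellian or $J$ is not simple.
\end{cor}

\begin{cor}\label{galois}
Let $k$ be a number field and $g\geq2$. Suppose that $D\in k[t]$ and that its Galois group over $k$ contains the alternating group of degree $2g+2$. Then the conclusions of Theorems \ref{dense} and \ref{affine} hold. This applies to $D=t^{2g+2}-t-1$.
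\end{cor}

\begin{rem}
These results have three limitations. The error terms are ineffective. Polynomials with multiple roots, which lead to generalized Jacobians, are not treated. Finally, under the hypothesis of Theorem \ref{affine}, Lemmas \ref{fonction e} and \ref{fonction y} give $\ha(a_n)=O(n^3)$, and we do not prove a lower bound of that order.
\end{rem}

\subsection{Conventions and strategy}

Varieties are defined over $\Qb$, which is embedded in $\C$. For a place $v$ of a number field $K$ we put $n_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$, and $|\cdot|_v$ extends the usual absolute value of $\mathbb Q_v$. A sum $\sum_v$ runs over the places of any number field over which its terms are defined. Line bundles on abelian varieties are rigidified at the origin and carry their canonical metrics $\|\cdot\|_v$ (see \cite{Zh}). Thus $\hh_L(x)=-\sum_vn_v\log\|b\|_v$ for every nonzero $b$ in the fibre $L_x$. A sequence in an irreducible variety is \emph{generic} if each proper closed subset contains only finitely many of its terms. By noetherianity, every sequence in a variety has a subsequence which is generic in some irreducible closed subset.

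Section 2 expresses the partial quotients as values of rational maps on $J$. The height of such a value is a N\'eron--Tate height minus a sum of local heights relative to the base locus. We bound this sum by the method of P.~Vojta \cite{Voj} and G.~Faltings \cite{Fal}, on a power $A^m$ of an abelian variety. The auxiliary section is made to vanish along the base locus in each of the $m$ factors separately, so the local contributions of the factors add up even when they come from different primes. In codimension $2$ the cost of each vanishing is quadratic in its order while the gain is linear, and for large $m$ the gain prevails.

The zero estimate requires that the multiples of a point avoid hypersurfaces of small height. This is proved in Section 3 by means of an inequality of G.~R\'emond \cite{Rem}. Section 4 contains the bound for the local heights, Section 5 the proofs of the theorems, and Section 6 those of the corollaries.

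\section{The continued fraction on the Jacobian}

The dictionary of this section is classical; see \cite{AR,Hon,PT,Zan}. We assume throughout that $D$ is not Pellian.

\subsection{Complete quotients and divisors}

Let $p_n/q_n$ be the convergents, with $p_0=a_0$ and $q_0=1$, and put $k_n=\deg q_n$. Thus $\deg a_n=k_n-k_{n-1}$ for $n\geq1$. The complete quotients are $\alpha_n=(r_n+\sqrt D)/s_n$, where the polynomials $r_n,s_n$ satisfy $r_0=0$, $s_0=1$ and
\begin{equation}\label{recurrence}
r_{n+1}=a_ns_n-r_n,\qquad s_ns_{n+1}=D-r_{n+1}^2,\qquad p_n^2-Dq_n^2=(-1)^{n+1}s_{n+1}.
\end{equation}
The conjugates $\alpha_n'=(r_n-\sqrt D)/s_n$ satisfy $\alpha'_{n+1}=1/(\alpha'_n-a_n)$. By induction they have negative degree for $n\geq1$. Writing $\lfloor\cdot\rfloor$ for the polynomial part, we obtain
\begin{equation}\label{floor}
\deg(r_n-\sqrt D)<\deg s_n,\qquad a_n=\big\lfloor 2\sqrt D/s_n\big\rfloor\qquad(n\geq1).
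\end{equation}

An effective divisor $E$ on $C$ will be called \emph{admissible} if it has degree at most $g$, avoids $\infty_\pm$ and contains no fibre of the map $t:C\to\PP^1$. We then put $\nu(E)=[E-(\deg E)\infty_-]\in J$, and we let $s_E$ be the monic polynomial whose divisor of zeros is $t_*E$. An effective divisor of degree $g$ which contains no fibre of $t$ is alone in its linear system. Applied to $E+(g-\deg E)\infty_-$, this shows that $\nu$ is injective.

\begin{lem}\label{diviseurs}
For $n\geq1$, let $E_n$ be the affine part of the divisor of $\varphi_n=p_{n-1}-q_{n-1}u$. Then $E_n$ is admissible of degree $g+1-\deg a_n$, the polynomial $s_{E_n}$ is proportional to $s_n$, and $\nu(E_n)=k_n\delta$.
\end{lem}

\begin{proof}
The function $\varphi_n$ has a zero of order $k_n$ at $\infty_+$ and a pole of order $k_{n-1}+g+1$ at $\infty_-$. This gives the degree of $E_n$ and the value of $\nu(E_n)$. The norm of $\varphi_n$ is $\pm s_n$ by \eqref{recurrence}. Since $D$ is squarefree, the ring of the affine curve is $\Qb[t]\oplus\Qb[t]u$. If $E_n$ contained the fibre above a point $c$, then $t-c$ would therefore divide both $p_{n-1}$ and $q_{n-1}$, which are coprime.
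\end{proof}

\subsection{Two rational functions}

Put $\Theta_i=\Theta-i\delta$ for $i\in\Z$. These prime divisors are distinct, because the polarization is principal and $\delta$ has infinite order. The class $x+g\infty_-$ contains an effective divisor through $\infty_-$ exactly when $x\in\Theta_0$, and one through $\infty_+$ exactly when $x\in\Theta_1$. Hence $\nu$ is an isomorphism from the variety of admissible divisors of degree $g$ onto $U=J\setminus(\Theta_0\cup\Theta_1)$.

For $x=\nu(P_1+\dots+P_g)\in U$, put $e(x)=t(P_1)+\dots+t(P_g)$.

\begin{lem}\label{fonction e}
The polar divisor of $e$ is $\Theta_0+\Theta_1$. There is a constant $b\in\Qb$ such that $a_n$ is proportional to $t+b+e(k_n\delta)$ whenever $\deg a_n=1$. If $n\geq1$ and $\deg a_n\geq2$, then $k_n\delta\in\Theta$.
\end{lem}

\begin{proof}
The birational morphism $\mathrm{Sym}^gC\to J$ is an isomorphism at the generic points of the divisors $\infty_-+\mathrm{Sym}^{g-1}C$ and $\infty_++\mathrm{Sym}^{g-1}C$, and maps them onto $\Theta_0$ and $\Theta_1$. The first assertion follows, as $t$ has simple poles at $\infty_\pm$. The second follows from \eqref{floor}, with $\sqrt D=t^{g+1}+bt^g+\cdots$. The third follows from Lemma \ref{diviseurs}, since then $\deg E_n\leq g-1$.
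\end{proof}

Let $\iota$ be the hyperelliptic involution. For $x=\nu(E)\in U$ there is a unique polynomial $r$ such that $r-u$ vanishes on $\iota E$ and $\deg(r-\sqrt D)<g$. Indeed the first condition determines $r$ modulo $s_E$, and the second selects one representative. The coefficients of $r$ are regular functions on $U$. The polynomial $D-r^2$ has degree at most $2g$; let $y(x)$ be its coefficient of $t^{2g}$. We denote by $\lambda_n$ the leading coefficient of $a_n$.

\begin{lem}\label{fonction y}
We have $\divi(y)=c\,(\Theta_0-2\Theta_1+\Theta_2)$ for some integer $c\geq1$. If $\deg a_n=\deg a_{n+1}=1$, then $y(k_n\delta)=4/(\lambda_n\lambda_{n+1})$.
\end{lem}

\begin{proof}
Let $x=\nu(E)\in U$. The function $\psi=(r-u)/s_E$ belongs to $H^0(C,E+\infty_--\infty_+)$. This space is a line, because $x+\delta\notin\Theta$. Now $y(x)=0$ if and only if $\psi$ vanishes twice at $\infty_+$. This amounts to $H^0(C,E+\infty_--2\infty_+)\neq0$, that is, to $x\in\Theta_2$. Hence $\divi(y)=c''\Theta_0+c'\Theta_1+c\,\Theta_2$ with $c\geq1$. As this divisor is principal, we have $c''+c'+c=0$, and then $(c'+2c)\delta=0$ by the theorem of the square. So $c'=-2c$ and $c''=c$.

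We have $\varphi_{n+1}/\varphi_n=-1/\alpha_{n+1}=(r_{n+1}-u)/s_n$. The affine part of $\divi(r_{n+1}-u)$ is therefore $E_{n+1}+\iota E_n$. By \eqref{floor}, the polynomial $r$ attached to $k_n\delta$ is $r_{n+1}$. By \eqref{recurrence}, $y(k_n\delta)$ is then the product of the leading coefficients of $s_n$ and $s_{n+1}$, which are $2/\lambda_n$ and $2/\lambda_{n+1}$.
\end{proof}

\section{Hypersurfaces of small height}

In this section and the next, $A$ is any abelian variety, $g\geq1$ denotes its dimension, and $P\in A(\Qb)$ generates a Zariski dense subgroup. We write $\hh=\hh_L$, where $L$ is a symmetric very ample line bundle. The image of $P$ in every nonzero quotient of $A$ has infinite order.

\subsection{The pigeonhole principle}

\begin{lem}\label{tiroirs}
Let $\mathcal S$ be an infinite set of positive integers, and let $m\geq2$ and $R\geq2$. There are $n_1,\dots,n_m\in\mathcal S$ and powers of two $\mu_1,\dots,\mu_m$, with $\mu_m=1$, such that
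$$n_i\geq R,\qquad \mu_i\geq R\mu_{i+1},\qquad|\mu_in_i-n_m|\leq n_m/R.$$
\end{lem}

\begin{proof}
Cover $\mathbb R/\Z$ by finitely many arcs of length $\log_2(1+1/R)$. One of them contains $\log_2n$ for infinitely many $n\in\mathcal S$. Among these integers choose $n_1,\dots,n_m$ increasing fast enough. Each $n_m/n_i$ is then within a factor $1+1/R$ of a power of two $\mu_i$.
\end{proof}

For such a choice put $x_i=n_iP$, $y_i=\mu_ix_i$ and $H=\hh(x_m)$. Then
\begin{equation}\label{tailles}
\hh(y_i)\asymp H,\qquad\hh(y_i-y_j)\ll H/R^2,\qquad\mu_1^2\ll H/R^2,\qquad\mu_1^2/\mu_i^2\ll n_i^2/R^2,
\end{equation}
with constants depending only on $\hh(P)$. We let $\pi_i:A^m\to A$ be the $i$-th projection followed by $[\mu_i]$, so that $\pi_i(x_1,\dots,x_m)=y_i$.

\subsection{R\'emond's inequality}

We use the following case of \cite[Th\'eor\`eme 1.2]{Rem}, in which no blowing up occurs.

\begin{thm}[R\'emond]\label{remond}
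Let $X$ be an irreducible projective variety of positive dimension, embedded in a projective space. Let $m\geq2$ and $\ell,M,B\geq1$ be integers. There is $c>0$ with the following property. Let $e_1,\dots,e_m$ be positive integers, let $z=(z_1,\dots,z_m)\in X^m(\Qb)$, and let $\M$ be a nef line bundle on $X^m$. Assume that:
\begin{enumerate}[(a)]
\item $\M$ has a section $\sigma$ with $\sigma(z)\neq0$, the bundle $\mathcal O(\ell e_1,\dots,\ell e_m)\otimes\M^{-1}$ is generated by sections $\zeta_1,\dots,\zeta_M$, and the products $\sigma\zeta_j$ are restrictions of multihomogeneous forms whose family of coefficients has height at most $B\sum e_i$;
\item $\M^{\dim Y}\cdot Y\geq\prod_ie_i^{\dim Y_i}$ for every product $Y=Y_1\times\dots\times Y_m$ of irreducible subvarieties which contains $z$;
\item $e_i\geq c\,e_{i+1}$ for $i<m$, and $h(z_i)\geq c$ for all $i$.
\end{enumerate}
Then
$$\sum_ie_ih(z_i)\leq c\Big(\ell\sum_ie_ih(z_i)-h\big(\zeta_1(z):\dots:\zeta_M(z)\big)\Big).$$
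\end{thm}

\subsection{Parameters of small height}

Vojta's inequality has been adapted to varying subvarieties by G.~Dill \cite{Dil}. Here it is enough to apply Theorem \ref{remond} to the total space of a family.

\begin{prop}\label{lent}
Let $W$ be a projective variety and let $w_n\in W(\Qb)$ satisfy $h(w_n)=o(n^2)$, for $n$ in an infinite set $\mathcal S$ of positive integers. Suppose that $(nP,w_n)_{n\in\mathcal S}$ is generic in an irreducible closed subset $X\subset A\times W$. Then $X$ is stable under all translations of $A$.
\end{prop}

\begin{proof}
Suppose not. After dividing by the identity component of the stabilizer of $X$, we may assume that this stabilizer is finite and that $A\neq0$. We embed $A$ in a projectively normal way by $L$, and $W$ by a very ample bundle $N$. We embed $X$ by the Segre map.

\emph{The special locus.} Let $X^{\mathrm{sp}}$ be the set of $(x,w)\in X(\C)$ such that the fibre $X_w$ contains $x+\exp(\C\xi)$ for some nonzero $\xi\in\Lie A(\C)$. This condition on $(x,w,\xi)$ says that all iterated derivatives along $\xi$ of the equations of $X$ vanish. It defines a Zariski closed subset of $X\times\PP(\Lie A)$, so $X^{\mathrm{sp}}$ is closed. Moreover $X^{\mathrm{sp}}$ is the union, over the countably many nonzero abelian subvarieties $A'$, of the closed sets $\{(x,w):x+A'\subset X_w\}$. None of them equals $X$. Hence $X^{\mathrm{sp}}\neq X$, and we may assume that no $(nP,w_n)$ lies in $X^{\mathrm{sp}}$.

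Take $m=g+1$ and apply Lemma \ref{tiroirs} with $R$ large. Put $e_i=\mu_i^2$ and $z_i=(x_i,w_{n_i})$. On $X^m$ consider the nef bundles
$$\mathcal Q=\bigotimes_{i<m}(\pi_i-\pi_{i+1})^*L,\qquad\M=\mathcal Q\otimes\bigotimes_iN_i^{e_i},$$
where $N_i$ is the pull-back of $N$ from the $i$-th factor.

\emph{Condition (a).} Take $\ell=4$. By the parallelogram law,
$$\mathcal O(4e_1,\dots,4e_m)\otimes\M^{-1}\simeq\bigotimes_{i<m}(\pi_i+\pi_{i+1})^*L\otimes\pi_1^*L^2\otimes\pi_m^*L^2\otimes\bigotimes_iN_i^{3e_i}.$$
For the $\zeta_j$ we take all products formed of one coordinate, raised to the appropriate power, in each factor on the right. Their number does not depend on $R$. We choose $\sigma$ in the same way for $\M$, using coordinates which do not vanish at $z$.

By projective normality, the product of a coordinate of $y-y'$ and a coordinate of $y+y'$ is a fixed form of bidegree $(2,2)$ in $(y,y')$. Likewise $[2]$ is given by fixed quartic forms, so $[\mu_i]$ is given by forms of degree $e_i$ and height $O(e_i)$. Hence (a) holds with $B$ independent of $R$.

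\emph{Condition (b).} Let $Y=\prod Y_i$ contain $z$, and let $b_i$ be the dimension of the image of $Y_i$ in $W$. The cycle $N^{b_i}\cdot Y_i$ is represented by a nonzero sum of components of general fibres of $Y_i\to W$. Let $V_i\times\{w\}$ be one of them. It has dimension $\dim Y_i-b_i$, and it is not contained in $X^{\mathrm{sp}}$, because $Y_i$ is not. With $V=\prod V_i\subset A^m$, nefness gives
$$\M^{\dim Y}\cdot Y\geq\Big(\prod_ie_i^{b_i}\Big)\,\mathcal Q^{\dim V}\cdot V.$$
Represent $c_1(L)$ by a translation invariant form. A term of $c_1(\mathcal Q)^{\dim V}$ contributes to the integral over $V$ only if it contains exactly $2\dim V_i$ differentials from the $i$-th factor. Hence, as in \cite[\S4]{Fal}, we have $\mathcal Q^{\dim V}\cdot V=I\prod e_i^{\dim V_i}$, where the integer $I$ is the value obtained when all the $\mu_i$ equal $1$.

We have $I\geq1$ as soon as the map $(v_i)\mapsto(v_i-v_{i+1})$ is generically finite on $V$. The kernel of its differential at a smooth point is $\bigcap_iT_{v_i}V_i\subset\Lie A$. No nonzero $\xi$ is tangent to $V_i$ at all its smooth points, for $V_i$ would then be stable under $\exp(\C\xi)$ and lie in the special locus. We can therefore choose $v_1,v_2,\dots$ in turn so that the dimension of the intersection drops at each step until it is zero. As $m>g$, this proves (b).

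\emph{Conclusion.} Condition (c) holds for large $R$. The bracket in Theorem \ref{remond} equals
$$\sum_{i<m}\hh(y_i-y_{i+1})+\sum_i\mu_i^2h(w_{n_i})+O(\mu_1^2).$$
By \eqref{tailles} and the hypothesis on $w_n$, this is $o(H)$ as $R\to\infty$. The left-hand side of the inequality is $\gg H$, a contradiction.
\end{proof}

\begin{cor}\label{evitement}
The sequence $(nP)_{n\geq1}$ is generic in $A$. Let $\phi:A\to\PP^g$ be a finite morphism and let $B\geq1$. There is $\varepsilon>0$ such that, for all large $n$, no nonzero form of degree at most $B$ and height at most $\varepsilon n^2$ vanishes at $\phi(nP)$.
\end{cor}

\begin{proof}
The first assertion follows from the case where $W$ is a point. If the second fails, we find forms $w_n$ of a fixed degree, for infinitely many $n$, with $w_n(\phi(nP))=0$ and $h(w_n)=o(n^2)$. Let $W$ be the projective space of forms of that degree. A subsequence of $(nP,w_n)$ is generic in an irreducible subvariety of $\{(x,w):w(\phi(x))=0\}$. By the proposition, some nonzero form vanishes on $\phi(A)=\PP^g$, which is absurd.
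\end{proof}

\section{Local heights in codimension 2}

\subsection{Definitions}\label{definitions}

Assume $g\geq2$, and let $Y_0\subset A$ be a closed subset of codimension at least $2$. We choose $L$ so that the ideal of $Y_0$, twisted by $L$, is generated by its sections. Let $X_1,X_2$ be two general such sections. By Bertini's theorem they define a subscheme $Y\supset Y_0$ of pure codimension $2$ which is generically reduced, hence reduced. Complete them to sections $X_0,\dots,X_g$ of $L$ without common zero. We obtain a finite flat morphism $\phi:A\to\PP^g$. For $x\notin Y$ define the local height
$$\gamma_v(x)=\log\frac{\max_j\|X_j(x)\|_v}{\max(\|X_1(x)\|_v,\|X_2(x)\|_v)}\geq0.$$

\begin{prop}\label{pgcd}
We have $\sum_vn_v\gamma_v(nP)=o(n^2)$ as $n\to\infty$.
\end{prop}

The proof occupies the rest of this section. Fix local parameters $z_1,\dots,z_g$ at the origin and a number field $K$ over which all the data are defined. Fix a finite set $S$ of places of $K$, containing the archimedean ones, outside which the following holds:
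\begin{itemize}
\item $A$ extends to an abelian scheme;
\item $L$ extends to a symmetric rigidified bundle generated by the $X_j$;
\item the $z_j$ are formal coordinates along the zero section.
\end{itemize}
Outside $S$, the canonical metrics come from these models, and $\phi$ remains finite and flat. For a place $v$ of an extension of $K$, we write $v\in S$ if $v$ lies above $S$.

Let $\tau\geq2$ be an integer and put $m=8g^2\tau^2$. Given integers $\mu_1\geq\dots\geq\mu_m\geq1$, consider on $A^m$ the symmetric ample bundle
$$\M=\bigotimes_{i<j}(\pi_i-\pi_j)^*L\otimes\bigotimes_i\pi_i^*L.$$
Let $Y_i\subset A^m$ be the inverse image of $Y$ by the $i$-th projection, and $\mathcal I_i$ its ideal. For a nonzero section $\sigma$ of $\M^d$, let $\|\sigma\|_v$ be its supremum norm on $A^m(\C_v)$, and put $h(\sigma)=\sum_vn_v\log\|\sigma\|_v$.

From now on, \emph{constants may depend on the fixed data and on $\tau$, but not on the $\mu_i$, on $d$, or on the points considered}. The notation $c_v$ stands for such a constant which depends only on the place of $K$ below $v$ and vanishes for $v\notin S$.

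\subsection{Local estimates}

By translation, the $z_j$ give coordinates around any point $x=(x_1,\dots,x_m)$. Multi-indices are written $\kappa=(\kappa_1,\dots,\kappa_m)$, with $\kappa_i\in\mathbb N^g$. Expand $\sigma$ at $x$ in a local frame, and suppose that no monomial strictly dividing $z^\kappa$ occurs. The coefficient of $z^\kappa$ then defines an element $\Delta^\kappa\sigma(x)$ of the fibre $\M^d_x$, independent of the frame.

\begin{lem}\label{cauchy}
In this situation the following estimates hold.
\begin{enumerate}[(i)]
\item For every $v$, we have $\log\|\Delta^\kappa\sigma(x)\|_v\leq\log\|\sigma\|_v+c_v(d\mu_1^2+|\kappa|)$.
\item Suppose that $v\notin S$, that no $x_i$ lies in $Y$, and that $\sigma$ is a section of $\mathcal I_i^{T_i}\M^d$ for each $i$. Then
$$\log\|\Delta^\kappa\sigma(x)\|_v\leq\log\|\sigma\|_v-\sum_i(T_i-|\kappa_i|)\,\gamma_v(x_i).$$
\end{enumerate}
\end{lem}

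\begin{proof}
\emph{Places outside $S$.} We may scale $\sigma$ so that $\|\sigma\|_v=1$. It then extends to the smooth model, and its Taylor coefficients in an integral frame are integral. This gives (i).

Since $\phi$ is flat on the model, the quotient of the structure sheaf of the model of $A$ by $(X_1,X_2)^T$ is flat over the valuation ring. This has two consequences. First, $\sigma$ lies in each $\mathcal I_i^{T_i}\M^d$ on the model. Second, the intersection of the ideals $\mathcal I_i^{T_i}$, which come from different factors, equals their product. The expansions of $X_1$ and $X_2$ at $x_i$ have integral coefficients, and their constant terms have absolute value at most $e^{-\gamma_v(x_i)}$. In a product of $T_i$ such series, each contribution to a term of degree at most $|\kappa_i|$ involves at least $T_i-|\kappa_i|$ constant terms. This gives (ii).

\emph{Places in $S$.} By Cauchy's inequality, it suffices to find an analytic frame $\omega$ of $\M$, on a polydisc of fixed radius around $x$, with $\big|\log\|\omega\|_v\big|\ll\mu_1^2$.

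If $v$ is archimedean, the pull-back of $\M$ by $\xi\mapsto x+\exp\xi$ has a frame of norm $\exp(-\frac\pi2\mathcal H(\xi,\xi))$, where $\mathcal H$ is the Riemann form of $\M$. The coefficients of $\mathcal H$ are $O(\mu_1^2)$.

If $v$ is finite, every small enough polydisc $G$ around the origin of $A(\C_v)$ is a subgroup. Addition is uniformly continuous on $A(\C_v)$ for the projective distance. So we can choose $G$ such that, on each coset of $G$, one of the $X_j$ has norm bounded below by a fixed positive constant. The homomorphisms $\pi_i$ and $\pi_i-\pi_j$ send $x+G^m$ into cosets of $G$. The product of the pull-backs of the corresponding sections is a suitable frame.
\end{proof}

\subsection{The auxiliary section}

In this subsection the $\mu_i$ are fixed and $d$ tends to infinity through the powers of $4$. Put
$$T_i=\tau d\mu_i^2,\qquad \mathcal V=H^0(A^m,\M^d),\qquad\mathcal W=\bigcap_iH^0(A^m,\mathcal I_i^{T_i}\M^d).$$

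\begin{lem}\label{dimension}
For large $d$ we have $\dim\mathcal W\geq\frac12\dim\mathcal V$.
\end{lem}

\begin{proof}
Let $L_i$ be the pull-back of $L$ by the $i$-th projection, so that $\pi_i^*L\simeq L_i^{\mu_i^2}$. The sheaf $\mathcal I_i^j/\mathcal I_i^{j+1}$ is a sum of $j+1$ copies of $L_i^{-j}|_{Y_i}$. Multiplication by $X_0^j$ embeds $L_i^{-j}|_{Y_i}$ in $\mathcal O_{Y_i}$. The $i$-th condition therefore has codimension at most
\begin{equation}\label{codim}
\frac{T_i(T_i+1)}2\,h^0(Y_i,\M^d)=(1+o(1))\,\tau^2d^{gm}\,\frac{\M^{gm-2}\cdot(\pi_i^*L)^2}{2\,(gm-2)!}.
\end{equation}
The last fraction is the coefficient of $w^2$ in the polynomial $\chi(\M\otimes\pi_i^*L^w)$.

An integral symmetric matrix $Q$ of size $m$ defines a class $L\otimes Q$ on $A^m$, whose Euler characteristic is $\chi(L)^m(\det Q)^g$. The class of $\M$ is the pull-back of $L\otimes Q$ by the isogeny $(\pi_1,\dots,\pi_m)$, for $Q=(m+1)\mathrm{Id}-\mathbf 1$, where all the entries of $\mathbf 1$ equal $1$. The inverse matrix is $(\mathrm{Id}+\mathbf 1)/(m+1)$, with diagonal entries $2/(m+1)$. Hence
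$$\chi(\M\otimes\pi_i^*L^w)=\chi(\M)\Big(1+\frac{2w}{m+1}\Big)^g.$$
We have $\dim\mathcal V=d^{gm}\chi(\M)$. Summing \eqref{codim} over $i$, we find
$$\frac{\dim\mathcal V-\dim\mathcal W}{\dim\mathcal V}\leq m\tau^2\binom g2\frac4{(m+1)^2}+o(1)\leq\frac{2g^2\tau^2}m+o(1)=\frac14+o(1).\qedhere$$
\end{proof}

\begin{lem}\label{siegel}
For large $d$ there is a nonzero $\sigma\in\mathcal W$ with $h(\sigma)\ll d\mu_1^2$.
\end{lem}

\begin{proof}
\emph{A small basis.} We use the theta group, as in \cite{Bos}. Fix a nonzero section $\sigma_0$ of $\M$. The section $[\sqrt d]^*\sigma_0$ of $\M^d$ has the same norms as $\sigma_0$. The theta group of $\M^d$ acts irreducibly on $\mathcal V$, by \cite{Mum}. Each of its elements multiplies each canonical metric by a constant, so its elements of finite order are isometries at all places. Every element is a scalar multiple of one of finite order. Hence $\mathcal V$ has a basis over $\Qb$ whose members all have the norms $\|\sigma_0\|_v$.

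We use this basis to identify $\mathcal V$ with a coordinate space, equipped with the Euclidean norm at archimedean places and the maximum norm elsewhere. This defines heights of vectors and of subspaces. A section with coordinate vector $\xi$ has height at most $h(\xi)+o(d)$.

\emph{The conditions.} Let $\Sigma\subset Y(\Qb)$ be the inverse image by $\phi$ of the set of points $(1:0:0:\omega_3:\dots:\omega_g)$, where the $\omega_j$ are roots of unity. It is Zariski dense in $Y$ and has bounded height. Let $\Sigma_i\subset Y_i$ be the set of points whose $i$-th coordinate lies in $\Sigma$ and whose other coordinates are torsion. It is Zariski dense in $Y_i$, and $\hh_{\M}\ll\mu_1^2$ on $\Sigma_i$.

As $Y_i$ is a reduced complete intersection, the powers of $\mathcal I_i$ coincide with its symbolic powers. So $\mathcal W$ is cut out by the conditions $\Delta^\kappa\sigma(x)=0$, where $1\leq i\leq m$, $x\in\Sigma_i$, $|\kappa_i|<T_i$, and $\kappa_j=0$ for $j\neq i$. Finitely many points $x$ suffice. We impose the conditions one at a time, by increasing $|\kappa|$. Each of them is then a well-defined linear form $\Lambda$ on the subspace $\mathcal V'$ cut out by the previous ones, once a basis of $\M^d_x$ is chosen.

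If $\Lambda\neq0$, taking determinants gives $h(\ker\Lambda)=h(\mathcal V')+\sum_vn_v\log\|\Lambda\|_v$, with operator norms. By Lemma \ref{cauchy}(i),
$$\sum_vn_v\log\|\Lambda\|_v\leq d\,\hh_{\M}(x)+O(d\mu_1^2+T_i)+o(d)\ll d\mu_1^2.$$
The number of nonzero forms met in this process is the codimension of $\mathcal W$, which is at most $\dim\mathcal W$. Hence $h(\mathcal W)\ll d\mu_1^2\dim\mathcal W$.

\emph{Conclusion.} The absolute Siegel lemma deduced from Zhang's theorem on successive minima \cite[Lemme 4.7]{DP} provides a nonzero $\xi\in\mathcal W$ with
$$h(\xi)\leq h(\mathcal W)/\dim\mathcal W+\tfrac12\log\dim\mathcal W+1.$$
The corresponding section has the required height.
\end{proof}

\subsection{The zero estimate}

The \emph{index} of a section at a point, for weights $e_1,\dots,e_m$, is the least value of $\sum_i|\kappa_i|/e_i$ over the monomials which occur in its expansion. We use the product theorem of \cite[\S3]{Fal}, in the following form (see also \cite{Eve}).

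\begin{thm}[Faltings]\label{produit}
Given $g$, $m$ and $\beta>0$, there is $c>0$ with the following property. Let $F$ be a nonzero form on $(\PP^g)^m$ over $\Qb$, of multidegree $(e_1,\dots,e_m)$ with $e_i\geq c\,e_{i+1}$. Suppose that $F$ has index at least $\beta$ at a point $(p_1,\dots,p_m)$, for the weights $e_i$. Then some $p_i$ lies on a proper subvariety $Z$ of $\PP^g$ with $\deg Z\leq c$ and $e_ih(Z)\leq c\,(e_1+h(F))$.
\end{thm}

Here $h(Z)$ is the height of the Chow form of $Z$. Specializing that form shows that $Z$ lies on a hypersurface of degree at most $c$ and height at most $h(Z)+O(1)$.

\begin{lem}\label{zeros}
Let $n_i$, $\mu_i$ and $x=(x_1,\dots,x_m)$ be given by Lemma \ref{tiroirs}, and let $\sigma$ be given by Lemma \ref{siegel}. If $R$ is large enough, the index of $\sigma$ at $x$ for the weights $d\mu_i^2$ is less than $1$.
\end{lem}

\begin{proof}
Let $\theta=\prod_{i<j}(\pi_i+\pi_j)^*X_0$. By the parallelogram law, which respects canonical metrics, $\sigma'=\sigma\theta^d$ is a nonzero section of $\bigotimes_i\pi_i^*L^{(2m-1)d}$ with $h(\sigma')\ll d\mu_1^2$. Let $\Phi=(\phi,\dots,\phi)$, of degree $q=(\deg\phi)^m$, and let $F$ be the norm of $\sigma'$ under $\Phi$. It is a nonzero form of multidegree $e_i=q(2m-1)d\mu_i^2$.

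The canonical metric of $L$ and the metric pulled back from $\PP^g$ differ by a factor at most $e^{c_v}$. On points whose coordinates all have absolute value $1$, we therefore have $\log|F|_v\leq q\log\|\sigma'\|_v+c_vd\mu_1^2$. The coefficients of $F$ satisfy the same bound, so $h(F)\ll d\mu_1^2$.

Suppose that the index of $\sigma$ is at least $1$. For large $R$, the map $\phi$ is \'etale at each $x_i$, by Corollary \ref{evitement}. Since $\sigma$ divides $\Phi^*F$, the index of $F$ at $\Phi(x)$ for the weights $e_i$ is at least $1/(q(2m-1))$. Moreover $e_i\geq R^2e_{i+1}$, so Theorem \ref{produit} applies for large $R$. Some $\phi(n_iP)$ thus lies on a hypersurface of bounded degree whose height is
$$\ll\mu_1^2/\mu_i^2\ll n_i^2/R^2,$$
by \eqref{tailles}. For large $R$ this contradicts Corollary \ref{evitement}.
\end{proof}

\subsection{Global estimate: proof of Proposition \ref{pgcd}}

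\begin{proof}
For large $n$ we have $nP\notin Y$, by Corollary \ref{evitement}. Faltings' approximation theorem \cite[Theorem 2]{Fal} states that, for a fixed place $v$ and $\varepsilon>0$, only finitely many $x\in A(K)\setminus Y$ satisfy $\gamma_v(x)>\varepsilon\hh(x)$. It is therefore enough to treat $\gamma=\sum_{v\notin S}n_v\gamma_v$.

Suppose that $\gamma(nP)\geq\eta\,\hh(nP)$ for some $\eta>0$ and all $n$ in an infinite set $\mathcal S$. Fix $\tau$ such that $(\tau-1)\eta\geq2$; this fixes $m$ and all the constants. Apply Lemma \ref{tiroirs} with $R$ large, and then Lemma \ref{siegel} with $d$ large. Let $\kappa$ realize the index of $\sigma$ at $x$ for the weights $d\mu_i^2$. Then $\Delta^\kappa\sigma(x)$ is defined and nonzero, and $|\kappa_i|<d\mu_i^2$ for all $i$, by Lemma \ref{zeros}.

We sum the estimates of Lemma \ref{cauchy}, using (i) in $S$ and (ii) outside $S$:
$$-d\,\hh_{\M}(x)=\sum_vn_v\log\|\Delta^\kappa\sigma(x)\|_v\leq O(d\mu_1^2)-(\tau-1)\,d\sum_i\mu_i^2\gamma(x_i).$$
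Now $\mu_i^2\gamma(x_i)\geq\eta\,\hh(y_i)$ and $\hh_{\M}(x)=\sum_{i<j}\hh(y_i-y_j)+\sum_i\hh(y_i)$. Dividing by $d$ and using \eqref{tailles}, we obtain
$$2\sum_i\hh(y_i)\leq\sum_i\hh(y_i)+O(H/R^2).$$
Since $\sum_i\hh(y_i)\geq H>0$, this is false for large $R$.
\end{proof}

\section{Growth of the partial quotients}

\subsection{Values of rational maps}

\begin{prop}\label{valeurs}
Let $P$ generate a Zariski dense subgroup of an abelian variety $A\neq0$. Let $f=(f_0:\dots:f_r)$ be a rational map from $A$ to $\PP^r$, where the $f_j$ are sections of a line bundle $\mathcal F$ with no common divisorial zero. Then $f(nP)$ is defined for large $n$, and
$$h(f(nP))=\Big(\tfrac12\,\hh_{\mathcal F\otimes[-1]^*\mathcal F}(P)+o(1)\Big)n^2.$$
The constant is positive unless $f$ is constant.
\end{prop}

\begin{proof}
Let $Y_0$ be the set of common zeros of the $f_j$. By Corollary \ref{evitement}, $nP\notin Y_0$ for large $n$. For $x\notin Y_0$ we have
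$$h(f(x))=\hh_{\mathcal F}(x)+\sum_vn_v\log\max_j\|f_j(x)\|_v.$$
If $Y_0$ is empty, the sum is bounded. Otherwise $\dim A\geq2$, and we choose $Y\supset Y_0$ as in \S\ref{definitions}. By the Nullstellensatz, a power of the ideal of $Y$ is contained in the ideal generated by the $f_j$. Hence there are an integer $N$ and constants $c_v$, almost all zero, such that
$$-N\gamma_v(x)-c_v\leq\log\max_j\|f_j(x)\|_v\leq c_v.$$
By Proposition \ref{pgcd}, the sum is $o(n^2)$ at $x=nP$. The formula follows, since the quadratic part of $\hh_{\mathcal F}$ is $\frac12\hh_{\mathcal F\otimes[-1]^*\mathcal F}$.

If $f$ is not constant, $\mathcal F$ is the bundle of a nonzero effective divisor. Such a divisor is the pull-back of an ample divisor on a nonzero quotient of $A$. The image of $P$ in that quotient has infinite order, so the constant is positive.
\end{proof}

\subsection{The general case: proof of Theorem \ref{general}}

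\begin{proof}
The degrees of the $a_n$ are eventually periodic, by Theorem \ref{zannier}. So there are $\rho,N\geq1$ with $k_{n+\rho}=k_n+N$ for large $n$. After multiplying $\rho$ and $N$ by the same integer, we may assume that the Zariski closure $A$ of the group generated by $P=N\delta$ is connected. It is nonzero because $D$ is not Pellian. Fix a large integer $n_0$ in a given class modulo $\rho$, and put $x_0=k_{n_0}\delta$. For $n=n_0+i\rho$ we have $k_n\delta=x_0+iP$.

Let $\Omega\subset J$ be the image of $\nu$, a constructible set. Since $\nu$ is injective, we can define a map $\Omega\to\PP^{g+1}$ which sends $\nu(E)$ to the vector of coefficients of $\lfloor\sqrt D/s_E\rfloor$. Its graph is constructible. By \eqref{floor} and Lemma \ref{diviseurs}, it sends $k_n\delta$ to the class of $a_n$.

The set $\Omega$ contains the points $x_0+iP$ for $i\geq0$, and these are dense in $x_0+A$. In characteristic zero, a map with constructible graph is a morphism on a dense open set. Hence there is a rational map $f$ on $A$ which agrees with $x\mapsto(\text{image of }x_0+x)$ on a dense open subset. By Corollary \ref{evitement}, this subset contains $iP$ for large $i$. Thus $f(iP)$ is the class of $a_{n_0+i\rho}$ for large $i$.

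Proposition \ref{valeurs} now gives $h(a_n)=(c+o(1))n^2$ along this residue class. If $c=0$, then $f$ is constant, so these $a_n$ are eventually proportional. The converse is clear.
\end{proof}

\subsection{The dense case: proof of Theorems \ref{dense} and \ref{affine}}

\begin{proof}
By Corollary \ref{evitement}, only finitely many positive multiples of $\delta$ lie on $\Theta$. By Lemma \ref{fonction e}, for large $n$ we have $\deg a_n=1$, and $k_n-n$ is constant. Let $f$ be a rational function on $J$ whose polar divisor is a sum of $w$ translates of $\Theta$. Proposition \ref{valeurs} and the theorem of the square give
\begin{equation}\label{translates}
h(f(k_n\delta))=\Big(\frac w2\,\hh_J(\delta)+o(1)\Big)n^2.
\end{equation}
For $f=e+b$ we have $w=2$ and $h(a_n)=h(f(k_n\delta))$, by Lemma \ref{fonction e}. This proves Theorem \ref{dense}.

For an integer $\ell\geq1$ put
$$f_\ell(x)=\prod_{i=0}^{2\ell-1}y(x+i\delta)^{(-1)^{i+1}}.$$
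By Lemma \ref{fonction y}, we have $f_\ell(k_n\delta)=\lambda_n/\lambda_{n+2\ell}$ for large $n$, and
$$\divi(f_\ell)=c\Big(-\Theta_0+3\Theta_1+4\sum_{i=2}^{2\ell-1}(-1)^{i+1}\Theta_i-3\Theta_{2\ell}+\Theta_{2\ell+1}\Big).$$
The $\Theta_i$ are distinct, so the polar divisor consists of $4\ell c\geq4\ell$ translates of $\Theta$. For fixed $\ell$, formula \eqref{translates} yields
$$\ha(a_n)+\ha(a_{n+2\ell})\geq h(\lambda_n/\lambda_{n+2\ell})\geq\big(2\ell\,\hh_J(\delta)+o(1)\big)n^2.$$

Let $\mathcal B$ be the set of $n$ with $\ha(a_n)\leq Bn^2$, and let $\ell_0$ be the integer part of $B/\hh_J(\delta)$. For each $\ell>\ell_0$, only finitely many $n$ satisfy both $n\in\mathcal B$ and $n+2\ell\in\mathcal B$. Fix $R\geq1$. In an interval of length $R$ lying far enough out, two elements of $\mathcal B$ of the same parity therefore differ by at most $2\ell_0$. Such an interval contains at most $2\ell_0+2$ elements of $\mathcal B$. The upper density of $\mathcal B$ is thus at most $(2\ell_0+2)/R$, for every $R$. This proves Theorem \ref{affine}.
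\end{proof}

\section{Corollaries}

\subsection{A gap in the growth: proof of Corollary \ref{gap}}

\begin{proof}
If $D$ is Pellian, the expansion is periodic and there is nothing to prove. Otherwise, by Theorem \ref{general}, all but finitely many of the integers considered lie in residue classes with $c_j=0$. Each of these classes contributes finitely many polynomials up to scalars. By Theorem \ref{dense}, the Zariski closure of $\Z\delta$ is a proper subgroup of $J$. It has positive dimension, so $J$ is not simple.
\end{proof}

\subsection{Large Galois groups: proof of Corollary \ref{galois}}

\begin{proof}
Yu.~Zarhin \cite{Zar} has shown that, in characteristic zero, the Jacobian of $u^2=D(t)$ has geometric endomorphism ring $\Z$ when $\deg D\geq5$ and the Galois group of $D$ is symmetric or alternating. So $J$ is simple. It remains to check that $D$ is not Pellian, which is done by a classical descent.

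Suppose that $p^2-Dq^2=c\in\Qb^\times$, with $q\neq0$ and $\deg p$ minimal. Then $\pm p/q$ is a convergent of $\sqrt D\in k((1/t))$. After scaling, we may assume that $p,q\in k[t]$ and $c\in k$. The alternating group has no subgroup of index $2$, so $D$ is irreducible over $k(\sqrt c)$. The polynomials $p-\sqrt c$ and $p+\sqrt c$ are coprime, and their product is $Dq^2$. For a suitable choice of $\sqrt c$, there are therefore $q_1,q_2\in\Qb[t]$ with $p-\sqrt c=Dq_1^2$ and $p+\sqrt c=q_2^2$. Then $q_2^2-Dq_1^2=2\sqrt c$, with $q_1\neq0$ and $\deg q_2<\deg p$. This contradicts minimality.

Finally, the Galois group of $t^{2g+2}-t-1$ over $\mathbb Q$ is the full symmetric group, by \cite{Osa}.
\end{proof}

\end{document}
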